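\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\exc}{exc}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
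\newtheorem{remark}[equation]{Remark}

\title[Moments of $L$-functions of hypersurfaces]{Moments of $L$-functions of odd-dimensional hypersurfaces over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the moment conjecture of Conrey, Farmer, Keating, Rubinstein and Snaith for the universal family of smooth hypersurfaces of any odd dimension over a fixed finite field $\bF_q$, as the degree tends to infinity. The field must be large in terms of the dimension and the order of the moment, but its characteristic is arbitrary. We also show that a positive proportion of these $L$-functions are non-zero at the central point. The proof has two parts. First, we extend Howe's computation of the limiting $\sigma$-moments from bounded degree to degree proportional to the number of zeroes. Second, we show that the remaining symplectic characters have exponentially small averages, by restricting to reducible hypersurfaces and comparing $p$-adic valuations of Frobenius eigenvalues.
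\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this work we compute moments on the critical circle of the $L$-functions of smooth odd-dimensional hypersurfaces over a fixed finite field (Theorem \ref{main.moments}). We then use a twisted form of the computation to prove a non-vanishing result at the central point (Theorem \ref{main.nonvanishing}).

Smooth hypersurfaces are one of the basic families of Katz and Sarnak \cite{KS}, who showed that their zeroes follow random matrix laws when $q\to\infty$ first and the degree $d\to\infty$ afterwards. For fixed $q$, Poonen's sieve \cite{Po} gives the limiting distribution of point counts \cite{BDFL,BK}. Howe \cite{Ho} found the limiting average of every fixed symmetric function of the zeroes and collected the answers in a $\sigma$-moment generating function (see also \cite{BH,Ho2}). These results see boundedly many coefficients of an $L$-function whose degree is about $d^{n+1}$, where $n$ is the dimension. A value on the critical circle depends on all the coefficients, and Howe points out (for Dirichlet characters) that his limit theorem reaches only truncations of the central value.

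Moments of such values are predicted by \cite{KeS,CFKRS}. For quadratic characters of $\bF_q(t)$, Florea evaluated the first four (see \cite{Fl} and its references). The $r$th moment is known for $q$ large in terms of $r$ by work of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Their proof uses homological stability in a range proportional to the number of zeroes. For hypersurfaces, already $d+2$ collinear points impose dependent conditions, so special configurations appear long before that range. Our proof does not use homological stability.

\subsection{Moments}
Fix an odd integer $n\geq1$ and put $\bP=\bP^{n+1}_{\bF_q}$. Let $S_d$ be the space of forms of degree $d$ on $\bP$, and let $U_d\subset S_d$ consist of the $F$ whose zero locus $X_F$ is a smooth hypersurface. We write $\bE$ for the average over $U_d(\bF_q)$. The space $V_F=H^n(X_{F,\overline{\bF}_q},\Ql)(n/2)$ is symplectic, of dimension
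\[ N=N_d=2g=\frac{d-1}{d}\left((d-1)^{n+1}-1\right). \]
If $\Theta_F$ is the geometric Frobenius on $V_F$, then
\[ L(F,u):=\det(1-u\Theta_F)=Z(X_F,q^{-n/2}u)/Z(\bP^n,q^{-n/2}u) \]
has its zeroes on $|u|=1$, and $u=1$ is the central point.

For a closed point $x$ of $\bP$, put $q_x=q^{\deg x}$ and $\pi_x=(q_x^{n+1}-1)/(q_x^{n+2}-1)$. For $u=(u_1,\dots,u_r)$, put $t_{i,x}=(q^{-n/2}u_i)^{\deg x}$ and
\[ M(u)=\prod_{i=1}^r Z(\bP^n,q^{-n/2}u_i)^{-1}\prod_x\Big(1-\pi_x+\pi_x\prod_{i=1}^r(1-t_{i,x})^{-1}\Big). \]
The Euler product is a specialization of the binomial $\sigma$-moment generating function of \cite[\S8.2]{Ho}. The result proved there says that each fixed coefficient of $\bE[\prod_iL(F,u_i)]$ tends to that of $M(u)$. The function $A(u)=M(u)\prod_{i\leq j}(1-u_iu_j)$ is holomorphic beyond the closed unit polydisc (Lemma \ref{lem.euler}).

\begin{maintheorem}[see Theorem \ref{thm.twisted}]\label{main.moments}
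Let $n\geq 1$ be odd and let $r\geq1$. There is a $q_0(n,r)$ such that, for every prime power $q\geq q_0(n,r)$ and some $c=c(n,r,q)>0$,
\[ \bE\Big[\prod_{i=1}^rL(F,u_i)\Big]=\sum_{\epsilon\in\{\pm1\}^r}\ \prod_{i=1}^ru_i^{g(1-\epsilon_i)}\,M(u_1^{\epsilon_1},\dots,u_r^{\epsilon_r})+O(\exp(-cd)) \]
as $d\to\infty$, uniformly for $|u_1|=\dots=|u_r|=1$. (The poles of the terms cancel in the sum.) In particular,
\[ \bE[L(F,1)^r]=P_r(N)+O(\exp(-cd)), \]
where $P_r$ is a polynomial of degree $r(r+1)/2$ with leading coefficient
\[ A(1,\dots,1)\prod_{j=1}^r\frac{j!}{(2j)!}. \]
\end{maintheorem}

This is the symplectic case of the recipe of \cite{CFKRS}, including all lower order terms.

\subsection{Non-vanishing}
Theorem \ref{main.moments} remains true with a mollifier of length proportional to $N$ inserted. This gives the following.

\begin{maintheorem}\label{main.nonvanishing}
Let $n\geq1$ be odd. For every prime power $q$ that is large enough in terms of $n$,
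\[ \liminf_{d\to\infty}\frac{\#\{F\in U_d(\bF_q):L(F,1)\neq0\}}{\#U_d(\bF_q)}>0. \]
\end{maintheorem}

\begin{remark}
Both theorems should hold for every $q$, and the limit in Theorem \ref{main.nonvanishing} should be $1$ (for quadratic characters, see \cite{KPS}). We prove neither statement, and we do not obtain the local spacing laws of \cite{KS}. For even $n$ one would also need cancellation in the sign of the functional equation, which the argument of \S\ref{s.weights} does not detect.
\end{remark}

\subsection{The method}
As in \cite{Sa,BDPW}, we expand $\prod_iL(F,u_i)$ in irreducible characters $\chi_\lambda(\Theta_F)$. We separate the $\lambda$ with $|\lambda|$ below a small multiple of $N$ from the rest.

For small $|\lambda|$, we must control sets of up to a small multiple of $N$ points that impose dependent conditions on $F$. Such a set concentrates on a subvariety cut out in degree well below $d$. We isolate this subvariety by an argument of Harder--Narasimhan type, and show that it contributes little for \emph{every} smooth $F$.

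For large $|\lambda|$, we restrict cohomology classes on $U_d$ to a linear space of reducible forms $GH$, with $G$ generic and $H$ of much smaller degree. Along this space most of $V_F$ comes from $V_G$. A global class is invariant under the monodromy of $G$. Since $X_G$ is ordinary, this invariance forces its Frobenius eigenvalue to be divisible by a large power of $q$, and hence to have large weight. We then count eigenvalues by Bombieri's $p$-adic method.

\subsection{Organization}
In \S\ref{s.setup} we set up the Euler products and the character expansion. In \S\ref{s.flats} we study dependent sets of points, and in \S\ref{s.low} we treat small $|\lambda|$. In \S\ref{s.weights} and \S\ref{s.degree} we bound the weights and the number of the eigenvalues that occur for large $|\lambda|$. Finally, in \S\ref{s.proofs}, we prove Theorems \ref{main.moments} and \ref{main.nonvanishing}.

\section{Euler products and symplectic characters}\label{s.setup}

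In this section we give two expansions of $\prod_iL(F,u_i)$, one over sets of points and one over characters.

\subsection{Conventions}
We take $q$ large in terms of $n,r$, and $d$ large in terms of $n,r,q$. Implied constants depend only on $n$ and $r$ unless we say otherwise. The exception is the notation $O(\exp(-cd))$, in which both $c>0$ and the constant may depend on $q$. We fix a prime $\ell$ different from the characteristic $p$ and an isomorphism $\Ql\cong\mathbb{C}$. Cohomology is taken over an algebraic closure. An algebraic number has \emph{weight} $w$ if all its conjugates have absolute value $q^{w/2}$, and we use \cite[\S3.3]{De} freely. We identify a finite set $D$ of closed points with its set of geometric points, so that $|D|=\sum_{x\in D}\deg x$.

\subsection{Local random variables}
Let $\one_x$ be the indicator function of $F(x)=0$, and define
\[ 1+\xi_x=\prod_{i=1}^r\frac{1-t_{i,x}/q_x}{1-\one_xt_{i,x}},\qquad \eta_x=-q_x^{-n/2}\Big(\one_x-\frac1{q_x}\Big). \]
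Write $\xi_D=\prod_{x\in D}\xi_x$ and $\eta_D=\prod_{x\in D}\eta_x$, the products being over closed points. Since $Z(\bP,T/q)=Z(\bP^n,T)/(1-T/q)$, we have
\begin{equation}\label{eq.euler}
\prod_iL(F,u_i)=\prod_i(1-q^{-n/2-1}u_i)^{-1}\sum_D\xi_D
\end{equation}
as power series in $u$. The $\eta_x$ will be used to build the mollifier. Let $\bE_x$ be the expectation in which $\one_x=1$ has probability $\pi_x$. This is the law of $\one_x$ for a uniform first order jet at $x$ conditioned to be non-zero. For $v=(v_1,v_2)$ put
\[ M(u,v)=\prod_i(1-q^{-n/2-1}u_i)^{-1}\prod_x\bE_x\big[(1+\xi_x)(1+v_1^{\deg x}\eta_x)(1+v_2^{\deg x}\eta_x)\big], \]
so that $M(u,0)=M(u)$.

\begin{lemma}\label{lem.euler}
We have
\[ M(u,v)=A(u,v)\,\frac{\prod_{i,j}(1-u_iv_j)}{(1-v_1v_2)\prod_{i\leq j}(1-u_iu_j)}, \]
where $A(u,v)$ is symmetric in $u$, holomorphic for $|u_i|,|v_j|\leq q^{1/7}$, and equal to $1+O(q^{-1/2})$ for $|u_i|,|v_j|\leq1$.
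\end{lemma}
\begin{proof}
Suppose all variables have absolute value at most $q^\theta$, where $0\leq\theta\leq 0.15$. The factor at a point $x$ of degree $m$ is
\[ 1+q_x^{-n-1}\Big(\sum_{i\leq j}(u_iu_j)^m-\sum_{i,j}(u_iv_j)^m+(v_1v_2)^m\Big)+O(q_x^{3\theta-n-3/2}). \]
The errors sum to $O(q^{3\theta-1/2})$. Now compare with the Euler product of $Z(\bP,q^{-n-1}y)=(1-y)^{-1}(1+O(|y|/q))$ at $y=u_iu_j$, $u_iv_j$ and $v_1v_2$.
\end{proof}

\subsection{Symplectic characters}
For a symmetric function $\varphi$ of $u$, put
\[ \cT[\varphi](u)=\sum_{\epsilon\in\{\pm1\}^r}\prod_iu_i^{g(1-\epsilon_i)}\frac{\varphi(u^\epsilon)}{\prod_{i\leq j}(1-u_i^{\epsilon_i}u_j^{\epsilon_j})}. \]
Let $\Omega(u)=\prod_{i<j}(u_i-u_j)\prod_{i\leq j}(1-u_iu_j)$. For a Schur polynomial $s_\nu$ we have
\begin{equation}\label{eq.weyl}
\Omega\cdot\cT[s_\nu]=\det\big(u_i^{\nu_j+r-j}-u_i^{2g+r+j-\nu_j}\big)_{i,j}.
\end{equation}
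By Weyl's formula, $(u_1\cdots u_r)^{-g}\cT[s_\nu]$ is therefore zero or, up to sign, an irreducible character of $\Sp(2r)$. In particular,
\begin{equation}\label{eq.polybound}
\cT[s_\nu](u)\ll(g+|\nu|)^{r^2}\qquad(|u_i|=1).
\end{equation}
Let $V_\lambda$ be the irreducible representation of $\Sp(2g)$ with highest weight $\lambda$, let $\chi_\lambda$ be its character, and let $\lambda'$ be the conjugate partition. The dual Cauchy identity \cite[Lemma 4]{BG} reads
\begin{equation}\label{eq.cauchy}
\prod_iL(F,u_i)=\sum_{\lambda_1\leq r,\ \lambda'_1\leq g}(-1)^{|\lambda|}\chi_\lambda(\Theta_F)\,\cT[s_{\lambda'}](u).
\end{equation}
Using square brackets for coefficients, \eqref{eq.weyl} then gives
\begin{equation}\label{eq.coefficient}
(-1)^{|\lambda|}\chi_\lambda(\Theta_F)=\Big[\prod_ju_j^{\lambda'_j+r-j}\Big]\ \Omega(u)\prod_iL(F,u_i).
\end{equation}
The right side involves $O(1)$ coefficients of $\prod_iL(F,u_i)$, each of total degree at most $|\lambda|$.

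\section{Flats and sparse sets}\label{s.flats}

In this section we study the matroid defined on the points of $\bP$ by the forms of a large degree $e$. We count its flats in \S\ref{ss.chains}. In \S\ref{ss.sparse} we choose $e$ and show that a set which is not concentrated on any flat imposes independent conditions on $S_d$.

\subsection{Betti numbers}
Write $b_i(Y)=\dim H^i_c(Y,\Ql)$. The following bounds are obtained by the method of Wan and Zhang \cite{WZ}.

\begin{lemma}\label{lem.betti}
Let $Y=W\setminus W'$ have dimension $w$, where $W,W'\subseteq\bP$ are cut out by forms of degree at most $m$.
\begin{enumerate}
\item We have $b_i(Y)\ll m^{n+1-\max(0,i-w)}$.
\item If $Y$ is a complete intersection of hypersurfaces of degree at most $m$, one of which has degree $m_1$, then $b_i(Y)\ll m_1m^{n+w-i}$ for $i\geq w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a general hyperplane $H$ and $i>w$, the Gysin map $H_c^{i-2}(Y\cap H)(-1)\to H^i_c(Y)$ is surjective, by Artin vanishing on $\bP\setminus H$. Slicing repeatedly, we reduce to the same statements for $i\leq w$ in a projective space of any dimension.

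By \cite[Theorem 1.1.2]{WZ}, a subvariety of $\mathbb{A}^k$ cut out in degree at most $m$ has total Betti number $O_k(m^k)$. This gives (1).

For (2) with $i=w$, let $B$ be the space of all tuples of $k=\operatorname{codim}Y$ forms of the given degrees, and let $\pi$ be the projection to $B$ of the complement of their common zero locus. Its source is smooth and is covered by $k$ opens affine over $B$. So $R\pi_!\Ql$ lies in perverse degrees $\geq\dim B+w+1$. Hence no local section of $R^{w+1}\pi_!\Ql$ has nowhere dense support, and every stalk has at most the generic dimension. It follows that $b_w(Y)$ exceeds the middle Betti number of a smooth complete intersection of the same type by at most $2$. That number is $O(m_1m^{k-1+w})$.
\end{proof}

\subsection{Chains of flats}\label{ss.chains}
For a set $Y$ of geometric points of $\bP$, let $I(Y)_e$ be the space of forms of degree $e$ vanishing on $Y$, and let $h(Y)$ be its codimension.

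\begin{definition}
A \emph{flat} is a closed subset of $\bP$ cut out by forms of degree $e$ over $\bF_q$. A \emph{chain} ending in $W$ is a sequence of flats $\emptyset=W_0\subsetneq W_1\subsetneq\dots\subsetneq W_s=W$ with $W\neq\bP$. Its \emph{layers} are the sets $Y_j=W_j\setminus W_{j-1}$. For a layer $Y$, put $\delta(Y)=\sum\deg(Y')\,e^{\dim Y'}$, summed over its geometric irreducible components $Y'$.
\end{definition}

The flats form a finite lattice, on which $h$ is strictly increasing and submodular.

\begin{lemma}\label{lem.chains}
There is an integer $C_0$, depending only on $n$, such that for all large $e$:
\begin{enumerate}
\item every chain ending in $W$ satisfies $\sum_j\delta(Y_j)\leq C_0h(W)$;
\item there are at most $q^{C_0h}$ chains whose last term $W$ has $h(W)=h$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use a case of the interpolation theorem of Chardin and Philippon \cite{CP}. If $z$ is an isolated zero of polynomials $f_1,\dots,f_{n+1}$ of degree at most $e$ on $\mathbb{A}^{n+1}$, then some polynomial of degree at most $(n+1)e$ vanishes at all their other zeroes but not at $z$. To see this, write $f_i(x)-f_i(y)=\sum_ja_{ij}(x,y)(x_j-y_j)$, and let $\mathcal{O}$ be the local ring at $y=z$ of the scheme $f(y)=0$. If $x$ is another zero, then $\det a(x,y)=0$ in $\mathcal{O}$, because some $x_j-y_j$ is a unit. On the other hand $\det a(z,y)$ generates the socle of $\mathcal{O}$ \cite{Wi}. Now apply to $\det a(x,y)$ a linear form on $\mathcal{O}$ that is non-zero on the socle.

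Let $h^+$ be defined like $h$, but in degree $(n+2)e$. Cut the $w$-dimensional components of $Y_j$ with $w$ general forms of degree $e$. The number of points obtained is their contribution to $\delta(Y_j)$. These points are isolated zeroes of $n+1$ general combinations of these forms and of $I(W_j)_e$. So they impose independent conditions in degree $(n+1)e$. Multiplying by an element of $I(W_{j-1})_e$ that vanishes at none of them, and summing over $w$, we find
\[ \delta(Y_j)\leq(n+1)\big(h^+(W_j)-h^+(W_{j-1})\big). \]
Also $h^+(W)\ll h(W)$. Indeed, divide the exponents of a standard monomial of degree $(n+2)e$ for the ideal of $W$ by $n+2$, and round each up or down so that they sum to $e$. This gives a standard monomial of degree $e$, and the map has bounded fibres. Thus (1) holds.

For (2), we first show that each layer $Y$ has a closed point of degree at most $\delta(Y)$. This is clear if $w=\dim Y$ is zero. Otherwise some $w$-dimensional component is defined over $\bF_{q^m}$ with $m\leq\delta(Y)/e$. For $Q=q^{me}$, Lemma \ref{lem.betti} gives $\#Y(\bF_Q)\geq Q^w-O(e^{n+1}Q^{w-1/2})>0$.

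In a chain that cannot be refined, $W_j$ is the smallest flat containing $W_{j-1}$ and any one closed point of $Y_j$. By (1), such a chain is determined by a sequence of closed points of total degree $O(h)$. There are $q^{O(h)}$ such sequences, and each chain has at most $2^h$ subchains.
\end{proof}

\subsection{Sparse sets}\label{ss.sparse}
From now on we put
\[ \gamma=\frac1{8n+8},\qquad K=\frac{4(C_0+2)}{\gamma},\qquad e=\Big\lfloor\frac d{12K}\Big\rfloor,\qquad k_0=\dim S_e. \]
Thus $e\asymp d$, $k_0\asymp N$ and $k_0\leq g$. A finite set $D$ of closed points is \emph{sparse} if $|D\cap W|\leq Kh(W)$ for every flat $W$. Any $e+1$ points impose independent conditions in degree $e$. So if $|D|\leq k_0$, a flat violating this inequality has $h(W)>e$ and $W\neq\bP$.

The next argument uses matroid partitions in the manner of Nagel and Trok \cite{NT}.

\begin{lemma}\label{lem.sparse}
Let $F$ be uniform in $S_d$.
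\begin{enumerate}
\item The values of $F$ on a union of six sparse sets are uniform and independent.
\item Let $D$ be a union of three sparse sets, and let $|J|\leq d/8$. The first order jets of $F$ on $J$ and its values on $D\setminus J$ are uniform and independent.
\end{enumerate}
\end{lemma}
\begin{proof}
If $D$ is sparse, then $|D'|\leq Kh(D')$ for every set $D'$ of geometric points of $D$. This is because the supermodular function $|D'|-Kh(D')$ has a unique largest maximizer, which is Galois stable.

Now let $D$ be a union of $m$ sparse sets and let $y$ be any geometric point. For non-empty $D'\subseteq D\setminus\{y\}$ we have
\[ |D'|\leq mKh(D')\leq2mK\big(h(D'\cup\{y\})-1\big). \]
By Edmonds' theorem \cite{Ed}, a matroid in which every subset has size at most $k$ times its rank is a union of $k$ independent sets. Apply this to the contraction by $y$. Then $D\setminus\{y\}$ is a union of $2mK$ sets, each lying on a hypersurface of degree $e$ that misses $y$. So a form of degree $2mKe$ vanishes on $D\setminus\{y\}$ but not at $y$. This gives (1). For (2), multiply also by squares of linear forms through the points of $J\setminus\{y\}$, and by one arbitrary linear form. This is possible since $6Ke+2|J|+1\leq d$.
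\end{proof}

Write $\bE_0$ and $\|\cdot\|$ for the uniform expectation and the $L^2$-norm on $S_d(\bF_q)$, and let $|u_i|=1$. Any non-empty product of at most six factors taken from $\xi_x,\overline{\xi}_x,\eta_x$ has $\bE_0$-mean $O(q_x^{-n-1})$. Let $\Phi$ be a product of at most three sums $\sum\xi_D$ or $\sum\eta_D$, each over an arbitrary family of sparse sets with $|D|\leq k_0$. By Lemma \ref{lem.sparse},
\begin{equation}\label{eq.L2}
\|\Phi\|^2\leq\prod_{\deg x\leq k_0}\big(1+O(q_x^{-n-1})\big)\leq d^{O(1)}.
\end{equation}

\section{Coefficients of small degree}\label{s.low}

In this section we evaluate the coefficients of total degree at most $k_0$ (Proposition \ref{prop.low}). We bound the Euler product over a layer in \S\ref{ss.layer}, use this to discard the sets that are not sparse in \S\ref{ss.dense}, and impose smoothness in \S\ref{ss.sieve}. Throughout, $|u_i|=1$.

\subsection{Points of a smooth hypersurface on a flat}\label{ss.layer}
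Fix $F\in U_d(\bF_q)$ and write $X=X_F$. For $Y\subseteq\bP$ locally closed and $Q=q^a$, put
\[ \Delta_a(Y)=Q^{-n/2}\big(\#(X\cap Y)(\bF_Q)-\#Y(\bF_Q)/Q\big). \]

\begin{lemma}\label{lem.defect}
Let $W\subseteq\bP$ be cut out by forms of positive degrees less than $d$. There is a unique multiset $\cN(W)$ of eigenvalues of $\Theta_F$ such that
\[ \Delta_a(W)=-\sum_{\theta\in\cN(W)}\theta^a+O_{F,W}(Q^{-1/2}). \]
If $W'\subseteq W$ is another such set, then $\cN(W')\subseteq\cN(W)$.
\end{lemma}
\begin{proof}
Let $G_1,\dots,G_m$ cut out $W$. For $b\in\mathbb{A}^m$, let $X_b\subset\bP^{n+2}$ be the hypersurface $F+\sum b_iG_ix_\infty^{d-\deg G_i}=0$. Its section by $x_\infty=0$ is $X$, so it is smooth along $X$. As $X_b\setminus X$ is affine of dimension $n+1$, the Gysin map $H^{i-2}(X)(-1)\to H^i(X_b)$ is surjective for $i\geq n+2$. For $i>n+2$ it is bijective, since powers of the hyperplane class survive. Therefore
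\[ \#(X_b\setminus X)(\bF_Q)=Q^{n+1}-\Tr\big(\mathrm{Frob}_Q\mid H^{n+2}(X_b)\big)+O_{F,W}(Q^{(n+1)/2}). \]
The spaces $H^{n+2}(X_b)$ form a quotient of the constant sheaf $H^n(X)(-1)$ on $\mathbb{A}^m$. On a dense open set it is a constant quotient, and we let $\cN(W)$ be its normalized eigenvalues. On the other hand, counting first over $b$ for each point of $\mathbb{A}^{n+2}$ gives
\[ \sum_{b\in\bF_Q^m}\#(X_b\setminus X)(\bF_Q)=Q^{m+n+1}+Q^{m-1}(Q-1)\big(1+Q^{1+n/2}\Delta_a(W)\big). \]
This proves the formula, and the formula determines $\cN(W)$. For $W'$, take a larger list of equations. The family for $W$ is then a subfamily of that for $W'$. The specialization map commutes with the surjections from $H^n(X)(-1)$, so the generic quotient for $W$ maps onto that for $W'$.
\end{proof}

Write $t(W)=\#\cN(W)$, which does not change under finite extension of $\bF_q$. For $Y=W\setminus W'$ put $\cN(Y)=\cN(W)\setminus\cN(W')$ and $t(Y)=t(W)-t(W')$. Since $\Delta_a(Y)$ is bounded in $a$, we see that
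\begin{equation}\label{eq.proper}
\dim(X\cap Y)<\dim Y\qquad\text{if }\dim Y>n/2.
\end{equation}

\begin{lemma}\label{lem.smalldefect}
Every flat $W\neq\bP$ satisfies $t(W)\ll h(W)\,d^{-1/(n+1)}$.
\end{lemma}
\begin{proof}
Let $w=\dim W$. If $w<n/2$, then $\Delta_a(W)\to0$ and $t(W)=0$. Suppose $w>n/2$. The least degree $m_1\leq e$ of a hypersurface containing $W$ satisfies $m_1\ll h(W)^{1/(n+1)}$. Cutting this hypersurface by $n-w$ general elements of $I(W)_e$ gives a complete intersection $W^\sharp\supseteq W$ of dimension $w$, defined over a finite extension. By \eqref{eq.proper}, $X\cap W^\sharp$ is a complete intersection of dimension $w-1$. Comparing weights and using Lemma \ref{lem.betti},
\[ t(W)\leq t(W^\sharp)\leq\sum_{i\geq n}b_i(X\cap W^\sharp)+\sum_{i\geq n+2}b_i(W^\sharp)\ll m_1d^{w-1}. \]
The claim follows because $h(W)\gg d^w$ and $w\leq n$.
\end{proof}

\begin{lemma}\label{lem.layer}
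For a layer $Y$, the series $\Pi_Y(z)=\sum_{D\subseteq Y}\xi_Dz^{|D|}$ is holomorphic on $|z|\leq q^\gamma$. For every chain ending in $W$,
\[ \prod_j\max_{|z|=q^\gamma}|\Pi_{Y_j}(z)|\leq q^{2h(W)}. \]
\end{lemma}
\begin{proof}
Let $w=\dim Y$. A variety of degree $m$ and dimension $k$ has $O(mQ^k)$ points over $\bF_Q$. Moreover $X$ is not a component of $\overline{Y}$, which lies on a hypersurface of degree $e<d$. So B\'ezout's theorem gives
\begin{equation}\label{eq.trivial}
\#(X\cap Y)(\bF_Q)+\#Y(\bF_Q)/Q\ll\delta(Y)\max(1,Q/d)^{\min(w,n-1)}.
\end{equation}
We have $\Pi_Y(z)=\prod_{x\in Y}(1+z^{\deg x}\xi_x)$. Compare the logarithm of each factor with $\sum_i\log\frac{1-z^{\deg x}t_{i,x}/q_x}{1-\one_xz^{\deg x}t_{i,x}}$. The linear terms agree, so
\[ \log\Pi_Y(z)=\sum_{i=1}^r\sum_{a\geq1}\Delta_a(Y)\frac{(zu_i)^a}{a}+R(z), \]
where $R$ is holomorphic on $|z|\leq q^\gamma$ and, by \eqref{eq.trivial},
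\[ R(z)\ll\sum_{x\in Y}q_x^{2\gamma-n}(\one_x+1/q_x)\ll\delta(Y). \]

Put $\Delta'_a=\Delta_a(Y)+\sum_{\theta\in\cN(Y)}\theta^a$. We claim that
\begin{equation}\label{eq.deltaprime}
\Delta'_a\ll\delta(Y)Q^{-2\gamma}+t(Y)\one_{Q\leq d^3}.
\end{equation}
If $w<n/2$, then $t(Y)=0$ and \eqref{eq.trivial} suffices. If $Q\leq d^{2+1/n}$, then $Q/d\leq Q^{(n+1)/(2n+1)}$, and \eqref{eq.trivial} gives $\Delta_a(Y)\ll\delta(Y)Q^{-1/4}$. In the remaining case we use the trace formula. By Lemma \ref{lem.defect}, $\Delta'_a$ is a signed sum of $a$th powers of numbers of weights $-k$ with $k\geq1$. Those of weight $-k$ come from $H_c^i(X\cap Y)$ with $i\geq n-k$ and from $H^i_c(Y)$ with $i\geq n+2-k$. By \eqref{eq.proper} and Lemma \ref{lem.betti} there are $O(d^{w+k})$ of them. Since $dQ^{-1/2}\leq Q^{-1/(4n+2)}$ and $d^w\ll\delta(Y)$, this proves \eqref{eq.deltaprime}.

The $\theta\in\cN(Y)$ contribute the polynomial $\prod_{i,\theta}(1-\theta zu_i)$ to $\Pi_Y$. Hence $\Pi_Y$ is holomorphic on $|z|\leq q^\gamma$, where
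\[ |\Pi_Y(z)|\leq(1+q^\gamma)^{rt(Y)}\exp\big(O(\delta(Y)+t(Y)d^{3\gamma})\big). \]
Multiply over the layers, and use $\sum_jt(Y_j)=t(W)$ with Lemmas \ref{lem.chains} and \ref{lem.smalldefect}. As $3\gamma<1/(n+1)$, the product is at most $q^{h(W)}\exp(O(h(W)))\leq q^{2h(W)}$.
\end{proof}

\subsection{Reduction to sparse sets}\label{ss.dense}
Put
\[ \Xi=\sum_{|D|\leq k_0}\xi_D,\qquad \Xi^{\mathrm{sp}}=\sum_{\substack{|D|\leq k_0\\ D\text{ sparse}}}\xi_D,\qquad \fm_a=\sum_{\substack{|D|=a\\ D\text{ sparse}}}\eta_D. \]
For the rest of this section let $\tau=\fm_{a_1}\fm_{a_2}$ with $a_1,a_2\leq k_0$. Note that $\fm_0=1$.

\begin{lemma}\label{lem.dense}
We have $\bE\big[|\Xi-\Xi^{\mathrm{sp}}|\,|\tau|\big]\leq d^{O(1)}q^{-e}$.
\end{lemma}
\begin{proof}
For a given $D$, the function $\exc(W)=|D\cap W|-Kh(W)$ is supermodular on the lattice of flats. So it has a smallest maximizer $W(D)$. By supermodularity, $W(D)=W$ if and only if
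\begin{enumerate}
\item[(a)] $\exc(W')<\exc(W)$ for all flats $W'\subsetneq W$, and
\item[(b)] $\exc(W')\leq\exc(W)$ for all flats $W'\supseteq W$.
\end{enumerate}
Condition (a) involves only $D\cap W$, and condition (b) involves only $D\setminus W$. Condition (b) implies that $D\setminus W$ is sparse, because $h(W\vee W')-h(W)\leq h(W')$. Also $W(D)=\emptyset$ exactly when $D$ is sparse. Therefore
\[ \Xi-\Xi^{\mathrm{sp}}=\sum_{\substack{W\neq\bP\\ h(W)>e}}\ \sum_{Kh(W)<k\leq k_0}P_{W,k}R_{W,k}. \]
Here $P_{W,k}$ is the sum of $\xi_D$ over the $D\subseteq W$ with $|D|=k$ that satisfy (a), and $R_{W,k}$ is a sum of $\xi_D$ over a family of sparse sets. More than half of $S_d(\bF_q)$ lies in $U_d$ \cite{Po}, so \eqref{eq.L2} gives $\bE|R_{W,k}\tau|\leq d^{O(1)}$.

To bound $P_{W,k}$, consider the poset of flats $W'\subsetneq W$ with $\exc(W')\geq\exc(W)$. It does not contain $\emptyset$, and it is empty exactly when (a) holds. If it is not empty, let $W^*$ be an element with the largest value of $\exc$. By supermodularity, $W'\mapsto W'\cap W^*$ maps the poset to itself, so the poset is contractible. Taking Euler characteristics, the indicator function of (a) is $\sum(-1)^{s-1}$, summed over the chains $W_0\subsetneq\dots\subsetneq W_s=W$ with $\exc(W_j)\geq\exc(W)$ for all $j\geq1$.

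These inequalities involve only the numbers $|D\cap Y_j|$, for which there are at most $4^k$ possibilities. Once these numbers are fixed, the sum over $D$ is a product of coefficients of the $\Pi_{Y_j}$. Cauchy's inequality and Lemmas \ref{lem.layer} and \ref{lem.chains} now give
\[ \sum_{W,k}\ \max_{F\in U_d(\bF_q)}|P_{W,k}|\leq\sum_{h>e}q^{(C_0+2)h}\sum_{k>Kh}(4q^{-\gamma})^k\ll q^{-e}, \]
since $4q^{-\gamma}\leq q^{-\gamma/2}$ and $\gamma K/2=2(C_0+2)$.
\end{proof}

\subsection{Imposing smoothness}\label{ss.sieve}

\begin{proposition}\label{prop.low}
The coefficients of total degree at most $k_0$ in $u$ of
\[ \bE\Big[\tau\prod_iL(F,u_i)\Big]\qquad\text{and}\qquad[v_1^{a_1}v_2^{a_2}]\,M(u,v) \]
differ by $O(\exp(-cd))$.
\end{proposition}
\begin{proof}
Let $s=\lfloor d/8\rfloor$. Write $\sigma_J$ for the indicator function of the event that $X_F$ is singular at all points of $J$, and $\#J$ for the number of closed points in $J$. The probability that $F\in S_d(\bF_q)$ has a singular point of degree greater than $s$ is $O(\exp(-cd))$. This is shown in the proofs of \cite[Lemmas 2.4 and 2.6]{Po}, and made explicit in \cite[\S2]{BK}. For all other $F$, pair $J$ with $J\cup\{x\}$ for one singular point $x$, if there is one. This gives
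\[ \Big|\one_{U_d}-\sum_{|J|\leq s}(-1)^{\#J}\sigma_J\Big|\leq\sum_{s<|J|\leq2s}\sigma_J, \]
and for the exceptional $F$ the same holds with $1$ added on the right. First order jets at $4s$ points are independent, so the square of the norm of the right side is at most
\[ q^{-s/2}\prod_x(1+3q_x^{-n-3/2})\ll q^{-s/2}. \]
By \eqref{eq.L2} and the Cauchy--Schwarz inequality,
\[ \bE_0[\one_{U_d}\Xi^{\mathrm{sp}}\tau]=\sum_{J,D_0,D_1,D_2}(-1)^{\#J}\,\bE_0[\sigma_J\xi_{D_0}\eta_{D_1}\eta_{D_2}]+O(\exp(-cd)). \]
Here $|J|\leq s$, the $D_i$ are sparse, $|D_0|\leq k_0$, $|D_1|=a_1$ and $|D_2|=a_2$. By Lemma \ref{lem.sparse}, each term is a product of local expectations. The factor at $x$ is $O(q_x^{-n-2})$ if $x\in J$, and $O(q_x^{-n-1})$ if $x$ lies in some $D_i$.

In this sum of products we may drop the condition $|J|\leq s$ at a cost of $d^{O(1)}q^{-s/2}$, as one sees by inserting the weight $q^{(|J|-s)/2}$. We may also drop sparseness. Indeed, insert the weight $q^{(|D_i\cap W|-Kh(W))/2}$. The terms with $|D_i\cap W|>Kh(W)$ then contribute at most
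\[ d^{O(1)}q^{-Kh(W)/2}\prod_{x\in W}\big(1+O(q_x^{-n-1/2})\big)\leq d^{O(1)}q^{-Kh(W)/2}\exp(O(\delta(W))). \]
By Lemma \ref{lem.chains}, the sum of this over the flats $W\neq\bP$ with $h(W)>e$ is at most $d^{O(1)}q^{-e}$.

The unrestricted sum over $J$ gives the factor $\prod_x(1-q_x^{-n-2})$ and replaces each local expectation by $\bE_x$. The same argument with $\Xi^{\mathrm{sp}}\tau$ replaced by $1$ shows that this factor is $\bE_0[\one_{U_d}]+O(\exp(-cd))$. By Lemma \ref{lem.dense}, $\bE[\Xi\tau]$ is thus, up to $O(\exp(-cd))$, the part with $|D_0|\leq k_0$ of the expansion of
\[ [v_1^{a_1}v_2^{a_2}]\prod_x\bE_x\big[(1+\xi_x)(1+v_1^{\deg x}\eta_x)(1+v_2^{\deg x}\eta_x)\big]. \]
This holds uniformly on the torus $|u_i|=1$, and so for each Taylor coefficient. Since $\xi_D$ vanishes to order $|D|$ at $u=0$, we conclude by \eqref{eq.euler}.
\end{proof}

\section{Weights for large partitions}\label{s.weights}

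In this section we show that, for large $|\lambda|$, all cohomology with coefficients in $V_\lambda$ has large weight. To allow for the mollifier, we work with the space $S_d(D)$ of forms vanishing on a finite set $D$. Put $U_d(D)=U_d\cap S_d(D)$, and let $\overline{U}$ be its image in the projective space $\bP(S_d(D))$. We may assume that $\overline{U}$ is not empty. The spaces $V_F$ form a lisse symplectic sheaf $V$ on $\overline{U}$. We write $V_\lambda$ also for the associated sheaf, which is self-dual and pure of weight $0$.

\subsection{Integrality, monodromy and ordinarity}
Consider a representation of the Galois group of a finitely generated extension of $\bF_q$. We call it \emph{$\alpha$-integral} if it comes from a lisse sheaf on some model whose Frobenius eigenvalues at every closed point $x$ become algebraic integers on multiplication by $q_x^\alpha$. This property passes to subquotients and to Tate twists by negative integers. We use three known results.

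\begin{enumerate}
\item[(I)] If the Frobenius eigenvalues of a constructible sheaf at all closed points are algebraic integers, the same holds for its higher direct images with proper supports \cite[5.2.2]{SGA7}. In particular $V$ is $(n/2)$-integral.
\item[(II)] For $n$ odd and $d\geq3$, the geometric monodromy group of $V$ on $U_d$ is the full symplectic group \cite[Theorem 11.4.9]{KS}.
\item[(III)] The members of a dense open subset of $U_d$ are ordinary \cite{Il}. For these, the $p$-adic slopes of Frobenius on $H^n$ are integers. As $n$ is odd, half of the slopes on $V_F$ are then at most $-1/2$.
\end{enumerate}

\subsection{Restriction to reducible hypersurfaces}

\begin{proposition}\label{prop.weights}
Let $1\leq f<d/2$, $|D|<\dim S_f$ and $b=N_d-N_{d-f}$. If $\lambda_1\leq r$, then every Frobenius eigenvalue on $H^*(\overline{U},V_\lambda)$ has weight at least
\[ \min\Big(\dim S_f-|D|,\ |\lambda|-\frac{(n+2)rb}2\Big). \]
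\end{proposition}
\begin{proof}
Let $m=\dim\bP(S_f(D))$, so that $m+1\geq\dim S_f-|D|$. Since $\overline{U}$ is smooth, $H^i(\overline{U},V_\lambda)$ has weights at least $i$. So we consider an eigenvalue $\beta$ in a degree $i\leq m$.

\emph{Step 1: restriction.} Let $\kappa$ be the function field of the affine space $S_{d-f}$, and let $G$ be the generic form of degree $d-f$, defined over $\kappa$. The map $H\mapsto GH$ embeds $\bP^m_\kappa=\bP(S_f(D))_\kappa$ linearly in $\bP(S_d(D))_\kappa$. The inclusion $j_0$ of $\overline{U}$ is affine, so $Rj_{0*}V_\lambda[\dim\overline{U}]$ is perverse. Restriction to a hyperplane lowers perverse degrees by at most one, and the complement of a hyperplane is affine. Artin vanishing, applied along a flag of linear subspaces, thus shows that
\[ H^i(\overline{U},V_\lambda)\to H^i(\bP^m_{\overline\kappa},Rj_{0*}V_\lambda) \]
is injective. No transversality is needed for this form of the Lefschetz theorem.

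By \cite[Theorem 4.1]{dJ} there is an alteration $Y\to\bP(S_d(D))$ with $Y$ smooth, such that the preimage $j:Y^\circ\to Y$ of $\overline{U}$ is the complement of a strict normal crossings divisor. We may assume that a lattice in $V(-n/2)$ is constant modulo $\ell^2$ on $Y^\circ$. The local monodromy along the boundary is then tame and unipotent. By the trace map, $V_\lambda$ is a direct summand of the derived pushforward of its pullback to $Y^\circ$. Put $Y'=\bP^m_\kappa\times_{\bP(S_d(D))}Y$. Proper base change gives a $\Gal(\overline\kappa/\kappa)$-equivariant injection
\begin{equation}\label{eq.injection}
H^i(\overline{U},V_\lambda)\hookrightarrow H^i(Y'_{\overline\kappa},Rj_*V_\lambda).
\end{equation}

\emph{Step 2: the stalks.} Let $z$ be any point of the scheme $Y'$, with image $y\in Y$, and let $\Gamma$ be the absolute Galois group of $\kappa(z)$. The inertia group $I$ at $y$ acts on $V$ unipotently, through $\mathbb{Z}_\ell(1)^k$ for some $k$. So $\Gamma$ acts on the graded space of the socle filtration for $I$. Let $V_z$ be the semisimplification of this representation. It is symplectic, since it is the semisimplification of a symplectic representation of an extension of $\Gamma$ by $I$. We have $(R^aj_*V_\lambda)_z=H^a(I,V_\lambda)$. By the Koszul complex, every constituent of this stalk is a constituent of $V_\lambda(V_z)(-a)$.

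The representation $V_z$ is $(n/2)$-integral. Indeed, the logarithms of monodromy embed $V/V^I$ in $V(-1)^k$. So each constituent of $V_z$ is a non-positive Tate twist of a constituent of $V^I=(j_*V)_y$. It remains to check the stalks of $j_*V$ at closed points. Choose a smooth affine curve through such a point that otherwise lies in $Y^\circ$. The stalk embeds in $H^1_c$ of the punctured curve with coefficients in $V$, so (I) applies.

Next, $V_G$ is a constituent of $V_z$. The hypersurface at $z$ is $X_G\cup X_H$ for some $H$ of degree $f$. The image of $\Gamma$ in $\Gal(\overline\kappa/\kappa)$ is open, so $\Gamma$ acts irreducibly on $V_G$ by (II). Lemma \ref{lem.betti} gives $b_n(X_G\cap X_H)\ll d^n$, which is less than $\dim V_G$. Hence the map
\[ H^n_c(X_G\setminus X_H)(n/2)\to V_G \]
is non-zero, and so surjective. Its kernel is therefore the radical of the intersection form. Extension by zero followed by specialization gives a second map $H^n_c(X_G\setminus X_H)(n/2)\to V^I$. This also preserves intersection forms, because $X_G$ has multiplicity one in the special fibre. Its kernel thus lies in the radical, and $V_G$ is a quotient of its image.

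It follows that $V_z=V_G\oplus B$, with $B$ symplectic of dimension $b$. Restrict $V_\lambda$ to $\Sp(V_G)\times\Sp(B)$:
\[ V_\lambda(V_z)=\bigoplus_\mu V_\mu(V_G)\otimes B_\mu. \]
Branching from $\Sp(2k)$ to $\Sp(2k-2)$ removes two horizontal strips, each of at most $r$ boxes. So only $\mu$ with $|\mu|\geq|\lambda|-rb$ occur. All coordinates of the torus weights of $V_\lambda$ lie in $[-r,r]$. So an eigenvalue on $B_\mu$ is a product of at most $rb/2$ eigenvalues on $B$, and $B_\mu$ is $\alpha$-integral for $\alpha=nrb/4$.

\emph{Step 3: valuations.} By Step 2 and noetherian induction, $Y'$ has a finite stratification by normal irreducible $\Sigma$ with the following property. Each $R^aj_*V_\lambda|_\Sigma$ is lisse, and each of its constituents is a direct summand of some $V_\mu(V_G)\otimes\cW$, with $|\mu|\geq|\lambda|-rb$ and with $\cW$ coming from an $\alpha$-integral lisse sheaf on a model of $\Sigma$. Since $V_G$ is pulled back from $\kappa$,
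\[ H^*_c(\Sigma_{\overline\kappa},V_\mu(V_G)\otimes\cW)=V_\mu(V_G)\otimes H^*_c(\Sigma_{\overline\kappa},\cW), \]
and the last factor is $\alpha$-integral by (I).

Regard $\beta$ as a character of $\Gal(\overline\kappa/\kappa)$ factoring through $\Gal(\overline{\bF}_q/\bF_q)$. By \eqref{eq.injection} it is a constituent of some $V_\mu(V_G)\otimes\cW'$, with $\cW'$ semisimple and $\alpha$-integral. This tensor product is semisimple, and $V_\mu(V_G)$ is irreducible and self-dual by (II). Hence the whole of $V_\mu(V_G)\otimes\beta$ is a constituent of $\cW'$, and so it is $\alpha$-integral.

Let $\mathrm{ord}$ be any $p$-adic valuation of $\overline{\mathbb{Q}}$ with $\mathrm{ord}(q)=1$. By (III) we can specialize $G$ to an ordinary closed point at which this integrality holds. There the highest weight gives a slope at most $-|\mu|/2$ on $V_\mu(V_G)$. Therefore $\mathrm{ord}(\beta)\geq|\mu|/2-\alpha$. As this holds for every such valuation, it holds also for $\overline\beta$. The weight of $\beta$ is thus
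\[ \mathrm{ord}(\beta\overline\beta)\geq|\mu|-2\alpha\geq|\lambda|-(n+2)rb/2.\qedhere \]
\end{proof}

\section{The number of eigenvalues}\label{s.degree}

To use Proposition \ref{prop.weights} at fixed $q$, we need to know that only $\exp(O(N))$ eigenvalues survive in the trace formula. In this section we prove this by the method of Bombieri \cite{Bo} and Adolphson and Sperber \cite{AS}. Haessig and Sperber \cite{HS} applied that method to symmetric and exterior powers in families. We encode smoothness by equations of low degree, as is done for square-free polynomials in \cite{GWX}.

\subsection{Dwork operators}
Let $\varphi$ be a polynomial in $z_1,\dots,z_s$ over $\bF_Q$, where $Q=p^a$. Dwork \cite{Dw} attaches to $\varphi$ a $p$-adic power series $\sum G_\nu z^\nu$ and a nuclear operator $\alpha_\varphi$ on a space of power series. The operator is a product of $a$ Galois conjugates of the matrix $(G_{p\nu-\mu})_{\nu,\mu}$. For a fixed non-trivial additive character $\psi$ of $\bF_p$, composed with the trace,
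\begin{equation}\label{eq.dwork}
\sum_{z\in(\bF_{Q^j}^\times)^s}\psi(\varphi(z))=(Q^j-1)^s\Tr\alpha_\varphi^j.
\end{equation}
We use the splitting function $\exp(\varpi(t-t^p))$ with $\varpi^{p-1}=-p$. If $\omega$ is a positive linear form on exponents with $\omega\leq1$ on the monomials of $\varphi$, then
\begin{equation}\label{eq.splitting}
\mathrm{ord}_p\,G_\nu\geq\omega(\nu)(p-1)/p^2.
\end{equation}

\subsection{A bound for the total degree}

\begin{proposition}\label{prop.degree}
Let $|D|\leq N$ and $m_1,\dots,m_r\leq N$. Let $\cX\to U_d(D)$ be the family with fibres $\prod_i\Sym^{m_i}X_F$. The zeta function of $\cX$ has at most $\exp(O(N))$ zeroes and poles, counted with multiplicity.
\end{proposition}
\begin{proof}
Let $Q=q^j$. If $X_F$ is smooth, the ideal generated by $F$ and its partial derivatives contains all forms of degree $(n+2)d$, by Macaulay's bound. So the system
\[ x_k^{(n+2)d}=A_kF+\sum_iA_{ik}\,\partial_iF\qquad(0\leq k\leq n+1) \]
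has $Q^C$ solutions in forms $A_k,A_{ik}$, with $C$ independent of $F$ and $j$. If $X_F$ is not smooth, it has none. Detect these equations and the equations $F|_D=0$ with additive characters. This gives a polynomial $\varphi_0(z)$ of degree at most $3$ in $O(N)$ variables, which include the coefficients of $F$. Summing $\psi(\varphi_0)$ over the other variables gives a power of $Q$ times the indicator function of $U_d(D)$.

Decompose $\bP$ into tori, indexed by $I$, and let $F_I(x)$ be the restrictions of $F$. Apply \eqref{eq.dwork} to the polynomials $yF_I(x)$. It shows that $Z(X_F/\bF_Q,T)$ is a product of $O(1)$ factors $(1-Q^kT)^{\pm1}$ and $\det(1-Q^kT\alpha_{yF_I})^{\pm1}$ with $k=O(1)$. Take coefficients of $T$, and decompose the space of $z$ into tori. Then $\#\cX(\bF_Q)$ becomes a sum of $\exp(O(N))$ terms
\[ \pm Q^k\sum_{z\in(\bF_Q^\times)^s}\psi(\varphi_0(z))\prod_{i=1}^R\Tr(\mathbb{S}_i\,\alpha_{yF_{I_i}}), \]
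and the list of terms does not depend on $j$. Here $R=O(1)$, $k$ and $s$ are $O(N)$, and $\mathbb{S}_i$ is a symmetric or exterior power, say the $l_i$th. Put
\[ \varphi=\varphi_0(z)+\sum_{i=1}^R\sum_{l=1}^{l_i}y_{il}F_{I_i}(x_{il}). \]
This is a polynomial over $\bF_q$. Let $\alpha$ be the restriction of $\alpha_\varphi$ to the series that are, for each $i$, symmetric or alternating in the pairs $(y_{il},x_{il})$ according to $\mathbb{S}_i$. Take the trace first in the variables $y,x$, and then use Dwork's trace formula in the variables $z$. This shows that the sum over $z$ above equals $(Q-1)^s\Tr\alpha^j$.

So $Z(\cX,T)$ is a product of $\exp(O(N))$ entire functions $\det(1-q^kT\alpha)$ and their inverses, with $k=O(N)$. Its reciprocal zeroes and poles are algebraic integers of weight $O(N)$, so they have $\mathrm{ord}_q=O(N)$. It therefore suffices to show, for $S>0$, that $\det(1-T\alpha)$ has at most $\exp(O(S+N))$ reciprocal zeroes with $\mathrm{ord}_q\leq S$.

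Define $\omega$ by giving each variable $z$ or $y$ the value $1/3$, and each variable $x$ the value $1/(3d)$. Then $\omega\leq1$ on the monomials of $\varphi$. The signed orbit sums of monomials form a basis for the space on which $\alpha$ acts. Let $\omega_1\leq\omega_2\leq\cdots$ be the values of $\omega$ on this basis. By \eqref{eq.splitting}, the $(\nu,\mu)$ entry of each matrix factor of $\alpha$ has $\mathrm{ord}_p\geq(p\,\omega(\nu)-\omega(\mu))(p-1)/p^2$. Expand the coefficient of $T^J$ in $\det(1-T\alpha)$ by the Cauchy--Binet formula. The row and column terms telescope, and $(1-1/p)^2\geq1/4$, so this coefficient has $\mathrm{ord}_q\geq(\omega_1+\dots+\omega_J)/4$.

If there are $J$ reciprocal zeroes with $\mathrm{ord}_q\leq S$, the Newton polygon therefore gives $\omega_1+\dots+\omega_J\leq4JS$. Hence $J\leq2\#\{i:\omega_i\leq8S\}$. A basis element is given by a monomial in $z$ and $R$ multisets of non-constant monomials $y^bx^\nu$, so
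\[ \#\{i:\omega_i\leq8S\}\leq\exp(24S)\,2^s\prod_{0\neq(b,\nu)\in\mathbb{Z}_{\geq0}\times\mathbb{Z}_{\geq0}^{n+1}}\big(1-\exp(-b-|\nu|/d)\big)^{-R}. \]
The logarithm of the product is $O(d^{n+1})=O(N)$, as required.
\end{proof}

\section{Moments and non-vanishing}\label{s.proofs}

In this section we combine Propositions \ref{prop.low}, \ref{prop.weights} and \ref{prop.degree} to obtain a twisted moment formula, and deduce Theorems \ref{main.moments} and \ref{main.nonvanishing}.

\subsection{Twisted moments}
Put $B(u,v)=M(u,v)\prod_{i\leq j}(1-u_iu_j)$.

\begin{theorem}\label{thm.twisted}
There is a $c_1=c_1(n,r)>0$ such that, for $q\geq q_0(n,r)$, $a_1,a_2\leq c_1N$ and $|u_i|=1$,
\[ \bE\Big[\fm_{a_1}\fm_{a_2}\prod_{i=1}^rL(F,u_i)\Big]=[v_1^{a_1}v_2^{a_2}]\,\cT[B(\cdot,v)](u)+O(\exp(-cd)). \]
\end{theorem}
\begin{proof}
Let $\tau=\fm_{a_1}\fm_{a_2}$. Put $c_\lambda=(-1)^{|\lambda|}\bE[\tau\chi_\lambda(\Theta_F)]$, and $c_\lambda=0$ if $\lambda_1'>g$. Define $c^\infty_\lambda$ by
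\[ [v_1^{a_1}v_2^{a_2}]B(u,v)=\sum_{\lambda_1\leq r}c_\lambda^\infty s_{\lambda'}(u). \]
By \eqref{eq.cauchy} and \eqref{eq.polybound}, it suffices to show that
\[ \sum_{\lambda_1\leq r}|c_\lambda-c_\lambda^\infty|\,(g+|\lambda|)^{r^2}=O(\exp(-cd)). \]
There are $d^{O(1)}$ terms with $|\lambda|\leq k_0$, and for these we apply \eqref{eq.coefficient} and Proposition \ref{prop.low}. Lemma \ref{lem.euler} and Cauchy's inequality on $|u_i|=q^{1/7}$, $|v_j|=1-1/N$ give $c_\lambda^\infty\ll_qNq^{-|\lambda|/7}$. It remains to bound $c_\lambda$ for $|\lambda|>k_0$.

Let $f$ be the integer part of a small multiple of $d$, depending only on $n$ and $r$, such that $(n+2)r(N_d-N_{d-f})\leq k_0$ and $\dim S_f\leq k_0$. Fix $c_0=c_0(n,r)>0$ with $\dim S_f\geq16c_0N$. Suppose $|D|\leq\frac12\dim S_f$. By Proposition \ref{prop.weights}, all weights of $H^*(\overline{U},V_\lambda)$ are at least $8c_0N$. By Poincar\'e duality and the trace formula, the sequence
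\[ j\mapsto\sum_{F\in U_d(D)(\bF_{q^j})}\chi_\lambda(\Theta_F) \]
is then a signed sum of $j$th powers of numbers of absolute value at most $q^{\dim S_d-4c_0N}$. On the other hand, $1/Z(\bP^n,T)$ is a polynomial of degree $n+1$. So \eqref{eq.coefficient} expresses this sequence as a sum of $O(1)$ terms $\pm q^{jk/2}\#\cX(\bF_{q^j})$, with $\cX$ as in Proposition \ref{prop.degree}. After cancellation it therefore involves at most $\exp(O(N))\leq q^{c_0N}$ powers. Taking $j=1$,
\[ \bE\Big[\chi_\lambda(\Theta_F)\prod_{x\in D}\one_x\Big]\ll q^{-3c_0N}. \]
Finally, $\tau$ is a linear combination of functions $\prod_{x\in D}\one_x$ with $|D|\leq2c_1N$, and the absolute values of the coefficients sum to $q^{O(c_1N)}$. For $c_1$ small we obtain $c_\lambda\ll q^{-2c_0N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.moments}]
The first assertion is the case $a_1=a_2=0$. By \eqref{eq.weyl} and Weyl's dimension formula, $\cT[s_\nu](1,\dots,1)$ is a polynomial in $N$ and $\nu$. Its leading term in $N$ is
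\[ s_\nu(1,\dots,1)\,N^{r(r+1)/2}\prod_{j=1}^r\frac{j!}{(2j)!}. \]
Summing against the exponentially decaying Schur coefficients of $A(u)$ gives the second assertion. Note that $A(1,\dots,1)\neq0$ by Lemma \ref{lem.euler}.
\end{proof}

\subsection{Mollification}
We extract mollified moments from Theorem \ref{thm.twisted} in the way Conrey and Snaith \cite{CS} extract them from the ratios conjecture. In this subsection implied constants may depend on $q$.

\begin{proof}[Proof of Theorem \ref{main.nonvanishing}]
Choose $k\asymp g$ with $k\leq c_1(n,r)N$ for $r=1,2$, and put
\[ \mathfrak{M}=\sum_{a=0}^k\binom{k-a+3}{3}\fm_a. \]
This is a real-valued function of $F$.

For $r=1$ we have $\cT[\varphi](1)=(g+1)\varphi(1)-\varphi'(1)$. Take $v=(v_1,0)$ and $\varphi(u)=A(u,v)(1-uv_1)$. Theorem \ref{thm.twisted} gives
\[ \bE[L(F,1)\mathfrak{M}]=[v_1^k]\frac{\cT[\varphi](1)}{(1-v_1)^4}+o(1)=A(1,(1,0))\Big(\frac{gk^2}2+\frac{k^3}6\Big)+O(g^2). \]
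By Lemma \ref{lem.euler}, this is $\gg g^3$.

For $r=2$, put $R(v)=\cT[B(\cdot,v)](1,1)$ and let $|v_j|=1-1/g$. Apply the maximum principle on the polydisc $|u_1-1|\leq1/g$, $|u_2-1|\leq2/g$. On its distinguished boundary, each of the three denominators in $\cT$ is $\gg1/g$, and $|1-u_i^{\pm1}v_j|\ll|1-v_j|$. Also $|1-v_1v_2|\geq1/g$. Hence $R(v)\ll g^4|1-v_1|^2|1-v_2|^2$, and
\begin{align*}
\bE[L(F,1)^2\mathfrak{M}^2]&=[v_1^kv_2^k]\frac{R(v)}{(1-v_1)^4(1-v_2)^4}+o(1)\\
&\ll g^4\Big(\int_{|y|=1-1/g}\frac{|dy|}{|1-y|^2}\Big)^2\ll g^6.
\end{align*}
By the Cauchy--Schwarz inequality, the proportion of $F$ with $L(F,1)\neq0$ is $\gg1$.
\end{proof}

\end{document}
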